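\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[a4paper]{geometry}
\usepackage[parfill]{parskip}
\usepackage{hyperref}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Roman{maintheorem}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\OO}{\mathcal O}
\newcommand{\LL}{\mathcal L}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fl}{\mathfrak l}
\newcommand{\e}{\mathbf e}
\newcommand{\Nm}{\mathrm N}
\newcommand{\mat}[4]{\begin{psmallmatrix}#1&#2\\#3&#4\end{psmallmatrix}}
\DeclareMathOperator{\tr}{tr}
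\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\sgn}{sgn}

\title{\bf Cubic exponential sums and the indivisibility\\ of central $L$-values over cubic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the reduction modulo a prime $\ell\geq5$ of the central $L$-values of an elliptic curve $E/\Q$ over cubic fields. Suppose that $E$ has good reduction at $\ell$ and surjective mod $\ell$ representation. We show that if the algebraic part of $L(E,1)$ is prime to $\ell$, then so is the algebraic part of $L(E/K,1)$ for infinitely many non-Galois totally real cubic fields $K$. For an arbitrary curve with $L(E,1)\neq0$ the conclusion holds for all but finitely many $\ell$. This is a cubic counterpart of theorems of Ono--Skinner and Bruinier on quadratic twists. The role of the Shintani lift is taken by a new modular form, whose coefficients are sums of closed geodesics twisted by cubic characters.
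\end{abstract}

\tableofcontents

\section{Introduction}

The subject of this paper is the central value of the $L$-function of an elliptic curve $E/\Q$ over a varying totally real field $K$. Let $N$ be the conductor of $E$, let $\Omega$ be its real N\'eron period, and let $D_K$ be the discriminant of $K$. We write
\begin{equation}
\LL(K)=\frac{\sqrt{D_K}\,L(E/K,1)}{\Omega^{[K:\Q]}} .
\end{equation}
When this number is non-zero, the conjecture of Birch and Swinnerton-Dyer identifies it with the order of the Tate--Shafarevich group of $E$ over $K$, up to local factors and torsion. A basic problem is to decide, for a given prime $\ell$ and a given degree, whether $\LL(K)$ is prime to $\ell$ for infinitely many $K$.

For quadratic fields much is known. Through the work of Shintani and Waldspurger, the central values of quadratic twists are essentially the squares of the coefficients of a form of half-integral weight, and such a form can be reduced modulo $\ell$. This led to the indivisibility theorems of Ono--Skinner \cite{OS}, Bruinier \cite{Bruinier}, Kohnen--Ono \cite{KO} and James--Ono \cite{JO}.

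Beyond degree two the known results are of a different nature. For twists by characters of unbounded order there are theorems of Ash--Stevens \cite{AS} and Vatsal \cite{Vatsal}. For characters of fixed order one can use congruences modulo the primes dividing that order, as do Fearnley--Kisilevsky--Kuwata \cite{FKK} and Kriz--Nordentoft \cite{KN}. For cubic fields such congruences say nothing about primes $\ell\geq5$. Gross has conjectured that the central values of cubic twists are squares of Fourier coefficients of quaternionic modular forms on $G_2$. This was proved for dihedral forms by Baki\'c--Horawa--Li-Huerta--Sweeting \cite{BHLS}, and reducible cubic algebras were studied by Kim--Yamauchi \cite{KY}. However, $G_2$ has no Shimura variety, so the arguments of the quadratic case do not carry over directly. To our knowledge the indivisibility problem for cubic fields and $\ell\geq5$ has remained open.

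In this paper we solve it, under mild hypotheses on $\ell$, by placing the relevant periods in the $q$-expansion of an ordinary holomorphic modular form. We now state the results. As usual $a_p=p+1-\#E(\F_p)$.

\begin{maintheorem}\label{thm:one}
Let $\ell\nmid6N$ be a prime such that $E[\ell]$ is irreducible and $\LL(\Q)$ is an $\ell$-adic unit. Let $p\nmid6N\ell$ be a prime with
\begin{equation}\label{eq:pcond}
p\equiv2 \pmod 3,\qquad (a_p-p-1)(a_p+p)(2a_p+p+1)\not\equiv0\pmod \ell ,
\end{equation}
and let $M$ be any positive multiple of $6N$ prime to $p\ell$. Then there is a non-Galois totally real cubic field $K$, totally ramified at $p$, unramified at $\ell$ and totally split at all primes dividing $M$, such that the rational number $\LL(K)$ is an $\ell$-adic unit.
\end{maintheorem}

Letting $p$ vary we obtain the following.

\begin{maintheorem}\label{thm:infinite}
There are infinitely many non-Galois totally real cubic fields $K$ for which $\LL(K)$ is an $\ell$-adic unit in each of the following cases:
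\begin{itemize}
\item[(i)] $\ell\nmid 6N$, the mod $\ell$ representation of $E$ is surjective, and $\LL(\Q)$ is an $\ell$-adic unit;
\item[(ii)] $L(E,1)\neq0$, and $\ell$ lies outside a finite set depending only on $E$.
\end{itemize}
In both cases any finite set of primes other than $\ell$ may be required to split completely in $K$.
\end{maintheorem}

For instance, (i) applies to the curves of conductor $11$ and every $\ell\geq7$.

\begin{remark}
For the fields in question $\LL(K)$ is an $\ell$-integral multiple of $\LL(\Q)$, see \eqref{eq:Wald}, so the hypothesis on $\LL(\Q)$ is necessary. The conjecture of Birch and Swinnerton-Dyer predicts that the $\ell$-Selmer group of $E$ over our fields is trivial. We prove the statement about $L$-values only.
\end{remark}

The modular form behind these results is built from the polynomials $f=x^3-3bx-c$ with three real roots. Put $D_f=\frac{27}4(4b^3-c^2)$. To a binary quadratic form $Q$ of discriminant $D_f$ we attach a weight $\kappa_f(Q)$. It is a product of cubic residue symbols outside a finite set $S$ of primes, and of freely chosen test functions at $S$. In essence it is the value at $Q$ of the cubic ring class character belonging to $f$. We set
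\begin{equation}\label{eq:Phi}
\Phi_f(z)=D_f^{k-1/2}\sum_Q\kappa_f(Q)\,Q(z,1)^{-k},\qquad \e(x)=e^{2\pi ix}.
\end{equation}

\begin{maintheorem}\label{thm:modular}
Let $k\geq5$ and let $\ell\notin S$ be a prime. There is a finite set $T$ of primes, disjoint from $S\cup\{\ell\}$, such that the Fourier coefficients in $z$ of
\begin{equation}
\Theta(z,\tau)=\sum_{\substack{f:\ D_f>0\\ b\text{ prime to }T}}\Phi_f(z)\,\e(3b\tau)
\end{equation}
are holomorphic modular forms in $\tau$ of weight $3k+1$, with a common level divisible only by primes in $S\cup T$.
\end{maintheorem}

\begin{remark}
The proof of theorem \ref{thm:modular} is modelled on Zagier's treatment of the Doi--Naganuma kernel \cite{Zagier}. Its arithmetic input is the identity of Duke--Iwaniec \cite{DI} between cubic exponential sums and Kloosterman sums with a cubic character. The link between that identity and the Weil representation of the symmetric cube is due to Mao--Rallis \cite{MR}, following Ginzburg--Rallis--Soudry \cite{GRS}. These authors work over fields containing the cube roots of unity, whereas we need a version over $\Q$. At the real place we use Kazhdan's cubic kernel \cite{Kazhdan}. The passage to theorem \ref{thm:one} rests on the $q$-expansion principle at an auxiliary prime, which is the method of Bruinier \cite{Bruinier}.
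\end{remark}

The weights are defined in section \ref{sec:weights}, and theorem \ref{thm:modular} is proven in section \ref{sec:theta}. Section \ref{sec:periods} relates the forms $\Phi_f$ to $L$-values, and theorems \ref{thm:one} and \ref{thm:infinite} are proven in section \ref{sec:p}. The evaluation of the exponential sums is deferred to appendix \ref{app:sums}.

\section{Cubic symbols and Hermitian matrices}\label{sec:weights}

\subsection{Notation}

Let $\psi=\e\cdot\prod_q\psi_q$ be the standard character of $\Q\backslash\A$. Put $\delta=\sqrt{-3}$ and $F=\Q(\delta)$, with ring of integers $\OO$, norm $\Nm$ and trace $\tr$. We write $F_q=F\otimes\Q_q$ and $\OO_q=\OO\otimes\Z_q$. On $F_q$ we use the coordinates and measure
\begin{equation}\label{eq:W}
W=\frac c2+\frac B{3\delta},\qquad dW=dc\,dB ,
\end{equation}
where $\Z_q$ has volume one.

For a prime $\fq$ of $F$ let $(x,y)_\fq$ be the cubic Hilbert symbol. We normalise it so that $(x,y)_\fq=(x/\fq)_3^{\ord y}$ when $\fq\nmid3$ and $x$ is a unit. It is trivial if one argument is a cube, for instance $-1$. The product $(x,y)_q=\prod_{\fq|q}(x,y)_\fq$ is inverted by conjugation, and is therefore trivial on $\Q_q^\times\times\Q_q^\times$. For $q\geq5$ we put $\rho(x)=\rho_q(x)=(x,q)_q$. This is a character of order three of $(\OO/q)^\times$, trivial on $\F_q^\times$.

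\subsection{The weights}\label{sec:kappa}

Let $\fq\nmid6$. Consider a matrix $x=\mat{x_1}{x_2}{x_3}{x_4}$ over $\OO_\fq$ with $x_3\neq0$ whose determinant is a non-zero cube. Suppose that it is \emph{primitive}, meaning that some entry is a unit. The Steinberg relation gives $(x_1x_4,x_2x_3)_\fq=1$, and we define
\begin{equation}\label{eq:t}
t_\fq(x)=\begin{cases}
1&\text{if $x_3$ is a unit},\\
(x_4,x_3)_\fq&\text{if $x_4$ is a unit},\\
(x_3,x_1)_\fq&\text{if $x_1$ is a unit},\\
(x_4,x_2x_3)_\fq=(x_2x_3,x_1)_\fq&\text{if $x_2$ is a unit}.
\end{cases}
\end{equation}
In the last line the value is $1$ if $x_1x_4=0$, in which case $x_2x_3$ is a cube. The cases agree where they overlap, because the symbol is tame. The function $t_\fq$ is locally constant, and invariant on both sides under integral upper unipotent matrices. With $J=\mat0110$, inspection of the four cases gives
\begin{equation}\label{eq:J}
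t_\fq(Jx)=(x_1,x_3)_\fq\,t_\fq(x),\qquad t_\fq(xJ)=(x_3,x_4)_\fq\,t_\fq(x).
\end{equation}

\begin{definition}
Let $q\geq5$ and $(A,W,b)\in\Q_q^\times\times F_q\times\Q_q^\times$. Put
\begin{equation}
H=\frac{\Nm W-b^3}{A},\qquad Y=\begin{pmatrix}A&W\\ \overline W&H\end{pmatrix},\qquad x=JY ,
\end{equation}
so that $\det x=b^3$. The \emph{standard weight} is $\kappa_q(A,W,b)=q^{2j}\prod_{\fq|q}t_\fq(q^{-3j}x)$ if $q^{-3j}x$ is integral and primitive for some $j\geq0$, and is zero otherwise.
\end{definition}

By \eqref{eq:t} the standard weight is invariant under each of the substitutions
\begin{equation}\label{eq:inv}
W\mapsto W+Az,\qquad A\mapsto\epsilon A,\qquad (W,b)\mapsto(\epsilon^3W,\epsilon^2b)\qquad(z\in\OO_q,\ \epsilon\in\Z_q^\times).
\end{equation}
If $Y$ is integral and $b$ is a unit it equals $\rho(W)^{\ord A}$, read as $1$ when $A$ is a unit.

Now fix a finite set $S$ of primes containing $2$ and $3$. For $q\in S$ choose a \emph{test function} $\kappa_q\in C_c^\infty(\Q_q^\times\times F_q\times\Q_q)$, and for $q\notin S$ take the standard weight. On rational triples we put $\kappa=\prod_q\kappa_q$. We also view $\kappa$ as a function of $Y$, equal to zero when $A=0$. It is supported on a lattice and is $O(|A|^{2/3})$.

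\begin{lemma}\label{lem:kubota}
There are an integer $M_0$, divisible only by primes in $S$, and a character $\varepsilon$ of order dividing three of $\Gamma(M_0)\subset SL(2,\OO)$, such that $\kappa(\gamma^*Y\gamma)=\varepsilon(\gamma)\kappa(Y)$ for all $\gamma\in\Gamma(M_0)$.
\end{lemma}

\begin{proof}
On matrices of cube determinant, Kubota's cocycle \cite{Kubota} is
\[
\sigma_\fq(g,h)=\big(\xi(gh)/\xi(g),\ \xi(gh)/\xi(h)\big)_\fq ,
\]
where $\xi$ is the first non-zero entry of the bottom row. For $\gamma=J$ or $\gamma$ upper unipotent, the quantities $t_\fq(\gamma x)\sigma_\fq(\gamma,x)/t_\fq(x)$ and $t_\fq(x\gamma)\sigma_\fq(x,\gamma)/t_\fq(x)$ are independent of $x$, by \eqref{eq:J}. The cocycle identity and local constancy extend this to all $\gamma\in SL(2,\OO_\fq)$.

The substitution $Y\mapsto\gamma^*Y\gamma$ sends $x$ to $(J\gamma^*J)x\gamma$. If $M_0$ is sufficiently divisible it preserves the test functions. On their support, each of the two multiplications changes $x_3$ by a factor that is a cube at all primes above $S$. The cocycles are then trivial at these primes, so their product over the remaining primes is $1$ by Hilbert reciprocity. Thus $\kappa$ is multiplied by a cube root of unity depending only on $\gamma$, and this is a character unless $\kappa=0$.
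\end{proof}

\subsection{Fourier transforms of the weights}

For $\alpha\in F_q$ let
\begin{equation}\label{eq:G}
G_q(\alpha,A,b)=|A|_q^{-2}\int_{F_q}\kappa_q(A,W,b)\,\psi_q\Big(-\frac{\tr\alpha W}{A}\Big)\,dW .
\end{equation}
For invertible $\alpha$ we say that $\kappa_q$ is \emph{represented at $\alpha$} by $\varphi\in C_c^\infty(\Q_q^2)$ if, for all $A,b\neq0$,
\begin{equation}\label{eq:rep}
G_q(\alpha,A,b)=(\alpha,A)_q^{-1}\,|A|_q^{-1}\int_{\Q_q}\varphi(A,v)\,\psi_q\Big(\frac{3bv-v^3/\Nm\alpha}{A}\Big)\,dv .
\end{equation}
By Fourier inversion in $b$, a test function is represented at every $\alpha$ by a function vanishing near $A=0$. For the standard weight we have the following result, proven in appendix \ref{app:sums}.

\begin{proposition}\label{prop:local}
Let $q\geq5$ and let $\kappa_q$ be the standard weight.
\begin{itemize}
\item[(i)] At $\alpha\in\OO_q^\times$ it is represented by the characteristic function of $\Z_q^2$.
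\item[(ii)] Its product with $1_{\Z_q^\times}(b)$ is represented at every $\alpha\in F_q^\times$.
\end{itemize}
\end{proposition}

\section{A modular generating series}\label{sec:theta}

Fix $k\geq5$. For $\alpha\in F^\times$ we put $G=\prod_qG_q$ and
\begin{equation}\label{eq:theta}
\theta_\alpha(\tau)=\sum_{b\in\Q_{>0}}\theta_\alpha(b)\,\e(3b\tau),\qquad
\theta_\alpha(b)=b^{3k/2}\sum_{A\in\Q^\times}\frac{G(\alpha,A,b)}{|A|}\,J_k\Big(\frac{4\pi|\alpha|b^{3/2}}{A}\Big).
\end{equation}
Here $J_k$ is the Bessel function. The function $G$ is supported on a lattice and is $O(|A|^{8/3})$. Since $|J_k(y)|\leq\min(1,|y|^k)$, the sum over $A$ converges absolutely and
\begin{equation}\label{eq:bound}
\theta_\alpha(b)\ll b^{3k/2}\big(1+|\alpha|b^{3/2}\big)^3 .
\end{equation}
For a finite set $T$ of primes outside $S$, we write $\theta_\alpha^T$ for the subseries in which $b$ is prime to $T$.

\subsection{The Weil representation of the symmetric cube}

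The metaplectic cover of $Sp(4)$ splits over the image of $\mathrm{Sym}^3:SL(2)\to Sp(4)$, whose Dynkin index is even. For $y\in\Q^\times$ we thus get a Weil representation $\omega_y$ of $SL(2,\A)$ on the Schwartz space of $\A^2$ \cite{Weil,MR}. At each place, $n(t)=\mat1t01$ acts by
\begin{equation}
\omega_y(n(t))\varphi(A,v)=\psi\Big(\frac{v^3-(v-At)^3}{Ay}\Big)\varphi(A,v-At).
\end{equation}
One of the two elements $\pm\mat0{-1}10$, which we call $w$, acts by a constant times the Fourier transform with kernel $\psi(-(AA'+3vv')/y)$. Summation over $\Q^2$ is invariant under $SL(2,\Q)$. If $q\geq5$ and $y\in\Z_q^\times$, then $1_{\Z_q^2}$ is fixed by $SL(2,\Z_q)$. We take $y=\Nm\alpha$.

\begin{proposition}\label{prop:theta}
Let $\varphi=\bigotimes_q\varphi_q$ be a Schwartz function on the finite adeles, with $\varphi_3$ vanishing near $A=0$. Let $\theta_\alpha[\varphi]$ be the series \eqref{eq:theta} in which each $G_q$ is defined by \eqref{eq:rep}. Then $\theta_\alpha[\varphi]$ is a holomorphic modular form of weight $3k+1$, and
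\begin{equation}\label{eq:transf}
\theta_\alpha[\varphi]\big|_{3k+1}\gamma=\theta_\alpha[\omega_y(\gamma)^{-1}\varphi]
\end{equation}
for every $\gamma\in SL(2,\Z)$ that fixes $\varphi_3$.
\end{proposition}

\begin{proof}
The symbols $(\alpha,A)_q$ have product one. Poisson summation in $b$ therefore gives
\begin{equation}\label{eq:thetasum}
\theta_\alpha[\varphi](\tau)=3\sum_{A\in\Q^\times}\sum_{v\in\Q}\varphi(A,v)\,\varphi_\tau(A,v),
\end{equation}
where
\begin{equation}
\varphi_\tau(A,v)=\frac1{|A|}\int_0^\infty b^{3k/2}J_k\Big(\frac{4\pi|\alpha|b^{3/2}}{A}\Big)\,\e\Big(\frac{v^3/y-3bv}{A}+3b\tau\Big)\,db .
\end{equation}
Two integrations by parts show that
\begin{equation}\label{eq:decay}
\varphi_\tau(A,v)\ll|A|^{-k-1}(1+|v/A|)^{-2}
\end{equation}
when $|A|$ is bounded below.

We next find the action of $SL(2,\R)$ on $\varphi_\tau$. Write $(A,v)=|\alpha|(a,x)$ and $x_j=x+\zeta^jz+\zeta^{-j}\bar z$, where $z\in\C$ and $\zeta=\e(1/3)$. Then $x_1x_2x_3=x^3-3x|z|^2+z^3+\bar z^3$. Polar coordinates with $b=|z|^2$ show that $\varphi_\tau$ is a constant multiple of
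\begin{equation}\label{eq:kazhdan}
\int_\C\mathcal K\cdot z^{3k}\,\e(3\tau|z|^2)\,dz,\qquad \mathcal K=|a|^{-1}\e(x_1x_2x_3/a).
\end{equation}
The kernel $\mathcal K$ extends to a tempered distribution on $\R^4$, namely the partial Fourier transform in $\xi$ of the measure $\int_\R\e(t(a\xi-x_1x_3))\,dt$ on the cone $a\xi=x_1x_3$. This measure is its own Fourier transform, and hence so is $\mathcal K$; compare \cite{Kazhdan}. We use \eqref{eq:kazhdan} to extend $\varphi_\tau$ to a tempered distribution on $\R^2$.

We have $\sum_jx_jx_j'=3xx'+3(z\bar z'+\bar zz')$. The Fourier transform in $z$ for this pairing takes $z^{3k}\e(3\tau|z|^2)$ to a constant times $\tau^{-3k-1}z^{3k}\e(-3|z|^2/\tau)$. Therefore $\omega_y(w)\varphi_\tau$ is a constant times $\tau^{-3k-1}\varphi_{-1/\tau}$. Also $\omega_y(n(t))\varphi_\tau=\varphi_{\tau+t}$. This is clear for $A\neq0$, and it persists because the measure on the cone gives no mass to $a=0$. It follows that
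\begin{equation}
\omega_y(g)\varphi_\tau=j(g,\tau)^{-3k-1}\varphi_{g\tau},\qquad g\in SL(2,\R),
\end{equation}
with $j$ the usual automorphy factor. Indeed, the two sides can differ only by a character of $SL(2,\R)$.

By the Bruhat decomposition of $\gamma$, formula \eqref{eq:transf} now reduces to one application of Poisson summation on $\Q^2$. The hypothesis at $3$ ensures that on both sides of that formula the finite weights vanish at $A=0$. To justify it for the distribution $\varphi_\tau$, apply it to the Schwartz function $(\varphi_\tau*\eta_\epsilon)\widehat\eta_\epsilon$, where $\eta_\epsilon$ is a compactly supported approximate identity. As $\epsilon\to0$, both sides converge by \eqref{eq:decay}.

Thus $\theta_\alpha[\varphi]$ is invariant under a congruence subgroup. Its coefficients grow polynomially, so it is holomorphic at the cusps.
\end{proof}

Combining this with proposition \ref{prop:local}, we see that $\theta_\alpha^T$ is modular, of level composed of primes in $S\cup T$, whenever $\alpha$ is a unit outside $S\cup T$.

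\subsection{Automorphic forms on $SL(2,\C)$ and a common level}

We shall have to sum over $\alpha$, and so we need a level that does not depend on it.

\begin{proposition}\label{prop:level}
Let $\ell\notin S$ be a prime. The span of all the series $\theta_\alpha$ is finite-dimensional, and is generated by those for which $\alpha$ is a unit at $\ell$. Consequently there is a finite set $T$, disjoint from $S\cup\{\ell\}$, such that all $\theta_\alpha^T$ are modular forms of a common level composed of primes in $S\cup T$.
\end{proposition}

\begin{proof}
On the hyperboloid of complex Hermitian matrices with $|W|^2-AH=1$ consider
\[
\Psi(Y)=W^k\big(|W|^2+(A-H)^2/4\big)^{-k-1/2}.
\]
This function is $SU(2)$-finite, and it is $O(\|Y\|^{-k-1})$ together with its Lie derivatives. It is a homogeneous solution of the wave equation, and hence an eigenfunction of the Laplacian of the hyperboloid with eigenvalue $1-k^2$. By lemma \ref{lem:kubota}, the absolutely convergent series
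\[
\mathcal F_b(g)=\sum_{\det Y=-b^3}\kappa(Y)\,\Psi(b^{-3/2}g^*Yg),\qquad g\in SL(2,\C),
\]
are automorphic forms for $\ker\varepsilon$. Their $SU(2)$-type and infinitesimal character do not depend on $b$. They therefore span a finite-dimensional space $\mathcal V$ \cite{HC}.

In the coordinates $A=a$, $W=az$ the Laplacian is $a^{-2}\Delta_z-a^{-1}\partial_aa^3\partial_a$. Solving Bessel's equation, and using the decay in $a$ together with $\Psi(-Y)=(-1)^k\Psi(Y)$, we find
\[
\int_\C\Psi(g^*Yg)\,\e(-\tr\alpha z)\,dz=\mathcal W_\alpha(g)\,|a|^{-1}J_k(4\pi|\alpha|/a)\qquad(\alpha\neq0).
\]
No $\mathcal W_\alpha$ vanishes identically. Otherwise all of them would, by the action of the torus, and $\Psi$ would be zero. Unfolding shows that the $\alpha$-th Fourier coefficient of $\mathcal F_b$ is a non-zero constant times $\mathcal W_\alpha(g)\,b^{3(1-k)/2}\theta_\alpha(b)$. It therefore suffices to prove that a form $\mathcal F\in\mathcal V$ is constant if its coefficients vanish at all $\alpha$ that are units at $\ell$.

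For each prime $\fl|\ell$ choose $z_\fl\in M_0\fl^{-1}\setminus M_0\OO$, and let $n_\fl$ be left translation by $n(z_\fl)$. The hypothesis gives $\prod_{\fl|\ell}(1-n_\fl)\mathcal F=0$. We use the following fact. Let $\Gamma_1\subset SL(2,\OO)$ have finite index and be dense in $SL(2,\OO_\fl)$. Then a continuous function invariant under $\Gamma_1$ and $n(z_\fl)$ is constant. Indeed, the group they generate is $\fl$-adically unbounded, so it contains the lattice $\Gamma_1$ with infinite index. It is then not discrete, and hence dense in $SL(2,\C)$ by Borel's density theorem.

Since $SL(2,\OO_\fl)$ is perfect, $\ker\varepsilon$ is dense in it. This settles the case of inert $\ell$. If $\ell=\fl\bar\fl$, the function $(1-n_{\bar\fl})\mathcal F$ is invariant under $n_\fl$, and under a subgroup of finite index containing the commutators of $\Gamma(M_0\bar\fl^2)$. It is thus constant, and it is zero because it has no constant term. Applying the same fact to $\mathcal F$ and $\bar\fl$ completes the argument.

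For the last assertion, choose generators $\theta_{\alpha_i}$ with each $\alpha_i$ a unit at $\ell$, and let $T$ consist of the primes outside $S$ at which some $\alpha_i$ is not a unit.
\end{proof}

\subsection{Binary quadratic forms and Theorem \ref{thm:modular}}

Let $f=x^3-3bx-c$ be rational with $D=D_f>0$. For a rational form $Q=[A,B,C]$ of discriminant $D$ with $A\neq0$, we define
\begin{equation}
\kappa_f(Q)=\kappa(A,W,b),
\end{equation}
with $W$ as in \eqref{eq:W}. Note that $H=4C/27$. The sum \eqref{eq:Phi} runs over these forms. By Zagier's calculation \cite{Zagier}, $\Phi_f=\sum_{m>0}a_m(\Phi_f)\e(mz)$, where $m$ runs through a lattice in $\Q$ and
\begin{equation}\label{eq:am}
a_m(\Phi_f)=C_k\,m^{\nu}D^{\nu/2}\sum_{A\in\Q^\times}\frac{\sgn(A)^k}{|A|^{1/2}}\,J_\nu\Big(\frac{\pi m\sqrt D}{|A|}\Big)\prod_qI_q(f,A,m),\qquad\nu=k-\tfrac12 .
\end{equation}
Here $C_k\neq0$ depends only on $k$, and
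\begin{equation}\label{eq:I}
I_q(f,A,m)=|A|_q^{-1}\int\kappa_q(A,W,b)\,\psi_q\Big(-\frac{mB}{2A}\Big)dB
=\int G_q(\alpha,A,b)\,\psi_q\Big(\frac{sc}A\Big)ds ,
\end{equation}
with $\alpha=s+3m\delta/4$. The second equality is Fourier inversion, since $\tr\alpha W=sc+mB/2$.

\begin{lemma}\label{lem:restrict}
With $\alpha=s+3m\delta/4$ and a constant $C_k'\neq0$,
\begin{equation}\label{eq:restrict}
\sum_{c^2<4b^3}a_m(\Phi_f)=C_k'\,m^{2k-1}\sum_{s\in\Q}|\alpha|^{-k}\,\theta_\alpha(b).
\end{equation}
\end{lemma}

\begin{proof}
Fix $A$ and apply Poisson summation in $c$. By \eqref{eq:I} the finite places contribute $|A|^{-1}G(\alpha,A,b)$. At the real place we use Sonine's integral \cite[\S12.13]{Watson}
\[
\int_{-R}^R(R^2-c^2)^{\nu/2}J_\nu\big(\lambda\sqrt{R^2-c^2}\big)e^{i\mu c}\,dc
=\sqrt{2\pi}\,R^k\lambda^\nu\,\frac{J_k\big(R\sqrt{\lambda^2+\mu^2}\big)}{(\lambda^2+\mu^2)^{k/2}},
\]
with $R=2b^{3/2}$, $\lambda=\sqrt{27}\pi m/(2|A|)$ and $\mu=-2\pi s/A$. Then $\sqrt{\lambda^2+\mu^2}=2\pi|\alpha|/|A|$, and we obtain the term indexed by $A$ on the right of \eqref{eq:restrict}. The double sum over $A$ and $s$ converges absolutely by the estimate giving \eqref{eq:bound}.
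\end{proof}

The proof uses only the second expression in \eqref{eq:I}. It therefore remains valid when one factor $G_q$ is replaced by another function of the same growth and bounded support that is locally constant in $s$.

\begin{proof}[\textbf{Proof of Theorem \ref{thm:modular}}]
Take $T$ from proposition \ref{prop:level}. By lemma \ref{lem:restrict},
\begin{equation}\label{eq:amTheta}
a_m(\Theta)=C_k'\,m^{2k-1}\sum_s|\alpha|^{-k}\,\theta_\alpha^T .
\end{equation}
The terms lie in one finite-dimensional space of modular forms, and the series converges coefficientwise. Its sum lies in the same space.
\end{proof}

\section{Geodesic periods of an elliptic curve}\label{sec:periods}

From now on $E$, $\ell$, $p$ and $M$ are as in theorem \ref{thm:one}, and $k=\ell$.

\subsection{The weights as ring class characters}

Call $(f,\beta)$ \emph{admissible} if the following conditions hold:
\begin{itemize}
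\item $b,c\in\Z[1/M]$, and $D_f$ is a positive integer prime to $M$;
\item $f$ splits completely over $\Q_q$ for every $q|M$;
\item $\beta\in\Z/2M$ satisfies $\beta^2\equiv D_f\pmod{4M}$.
\end{itemize}
Let $\mathcal Q(D,\beta)$ be the set of integral forms of discriminant $D$ with $M|C$ and $B\equiv\beta\pmod{2M}$. Its classes under $\Gamma^0(M)$ correspond bijectively to the $SL(2,\Z)$-classes of integral forms of discriminant $D$ \cite[\S I.1]{GKZ}.

In this section $\kappa_f(Q)$ denotes the product of the standard weights over all $q\nmid M$. We let $\Phi_{f,\beta}$ be the sum \eqref{eq:Phi} over those $Q\in\mathcal Q(D_f,\beta)$ with $A$ prime to $M$.

The basic example is $(f_0,1)$ with $f_0=x^3-x$. Here $b=1/3$ and $D=1$. At a prime dividing $A$ we have $W\equiv\pm\delta^{-3}$, which is a cube. Hence $\kappa_{f_0}=1$, and we give it this value also when $A=0$.

If $f$ defines a non-Galois cubic field $K$, then $D_f/D_K$ is the square of an integer. By Hasse \cite{Hasse}, the normal closure of $K$ corresponds to a pair $\chi,\bar\chi$ of primitive cubic characters of the narrow class group of discriminant $D_K$.

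\begin{lemma}\label{lem:chi}
Let $(f,\beta)$ be admissible and let $f$ define a non-Galois cubic field $K$. For one of the two choices of $\chi$ there are numbers $e_d\in\OO$ such that $\kappa_f(dQ)=e_d\,\chi(Q)$ for all primitive $Q$ of discriminant $D_f/d^2$. If $D_K\nmid D_f/d^2$, this is to be read as $\kappa_f(dQ)=0$.
\end{lemma}

\begin{proof}
We first show that $\kappa_f$ is invariant under $SL(2,\Z)$. For translations this is \eqref{eq:inv}. By \eqref{eq:J} and \eqref{eq:inv}, the substitution $[A,B,C]\mapsto[C,-B,A]$ multiplies $\kappa_f$ by
\[
\prod_{q\nmid M}(\overline W,AH)_q=\prod_{q|M}(W,AH)_q .
\]
Since $\overline W=c-W$, we have $AH=-(W-W_+)(W-W_-)$, where $W_\pm=c/2\pm\sqrt{D_f}/(3\delta)$. These are the cubes of the Lagrange resolvents $(r_1+\zeta^{\pm1}r_2+\zeta^{\mp1}r_3)/3$ of the roots $r_i$ of $f$. They are therefore cubes in $F_q$ for $q|M$. Hence $(W,W-W_\pm)_q=(W/W_\pm,1-W/W_\pm)_q=1$, as required.

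Next let $r$ be a prime not dividing $MD_f$ at which $b$ is a unit. Passing from $[A,B,rC]$ to $[rA,B,C]$ is composition with the prime $\mathfrak r=(r,\sqrt{D_f}-B)$. By \eqref{eq:inv} it multiplies $\kappa_f$ by $\rho_r(W)$, and $W\equiv W_+\pmod{\mathfrak r}$. By Cardano's formula $W_+$ is a Kummer generator for the splitting field of $f$ over $\Q(\sqrt{D_f},\delta)$. The norm of $\mathfrak r$ from this field to $\Q(\sqrt{D_f})$ is $\mathfrak r^2$. Thus $\rho_r(W)=\chi(\mathfrak r)$, for a choice of $\chi$ independent of $\mathfrak r$. Such primes $\mathfrak r$ represent every class, and the lemma follows.
\end{proof}

\subsection{Periods and central values}

Let $g_E$ be the newform of $E$ and put $\eta=2\pi i\,g_E(z/N)\,dz/N$, a differential invariant under $\Gamma^0(N)$.

There is a prime $r\equiv1\pmod{M\ell}$ with $a_r\not\equiv2\pmod\ell$. Otherwise, by Chebotarev's theorem, the absolutely irreducible representation $E[\ell]$ would be unipotent, hence trivial, on the Galois group of a cyclotomic field. For such $r$ the operator $T_r-r-1$ takes paths between cusps to closed cycles. Moreover $\ell$ does not divide the Manin constant \cite{Mazur}, and $E$ has no $\ell$-isogeny. Hence all modular symbols $\Omega^{-1}\operatorname{Re}\int\eta$ are $\ell$-integral rational numbers.

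Let $C_Q$ be the oriented geodesic of $Q$, modulo its stabiliser in $\Gamma^0(M)$. We put
\begin{equation}
P(f,\beta)=\frac1\Omega\sum_{Q\in\mathcal Q(D_f,\beta)/\Gamma^0(M)}\kappa_f(Q)\int_{C_Q}\eta .
\end{equation}
We define $P(D,\chi)$ in the same way, using the primitive forms of discriminant $D$ and the weight $\chi(Q)$, and suppressing $\beta$ from the notation. Both weights are invariant under $[A,B,C]\mapsto[-A,B,-C]$, which reflects $C_Q$ in the imaginary axis. So only the real parts of the integrals contribute, and the periods lie in $\OO_{(\ell)}=\OO\otimes\Z_{(\ell)}$. Clearly
\begin{equation}\label{eq:P0}
P(f_0,1)=\pm\LL(\Q).
\end{equation}

We shall use Waldspurger's formula in the explicit form given by Popa \cite{Popa} for conductor one, and by Cai--Shu--Tian \cite{CST} and Longo--Martin--Hu \cite{LMH} in general. Let $\chi$ be a primitive ring class character of discriminant $D>0$, with $D$ prime to $N$ and all primes dividing $N$ split in $\Q(\sqrt D)$. Then, up to a power of two, $\Omega^2|P(D,\chi)|^2=\sqrt D\,L(E/\Q(\sqrt D),\chi,1)$. Since $L(E/K,s)=L(E,s)L(E/\Q(\sqrt{D_K}),\chi,s)$, this gives
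\begin{equation}\label{eq:Wald}
\LL(K)=\LL(\Q)\,|P(D_K,\chi)|^2\qquad\text{up to a power of two.}
\end{equation}

\begin{lemma}\label{lem:divisible}
In the situation of lemma \ref{lem:chi}, if $\LL(K)$ is not an $\ell$-adic unit then $P(f,\beta)\in\ell\OO_{(\ell)}$.
\end{lemma}

\begin{proof}
The complex conjugate of $P(D_K,\chi)$ is $P(D_K,\bar\chi)$. The Fricke involution shows that these two numbers differ by a root of unity. By \eqref{eq:Wald} some prime above $\ell$ divides $P(D_K,\chi)$, and therefore $\ell$ does.

Now let $D=D_Ki^2$ with $i$ prime to $M$, and let $q\nmid M$. Sort the $q+1$ neighbours of a form by the discriminant of their primitive part. This gives the usual relation
\[
a_qP(D,\chi)=P(q^2D,\chi)+e\,P(D',\chi),\qquad e\in\OO ,
\]
where $D'=D/q^2$ if $q|i$, and $D'=D$ otherwise. No smaller discriminant occurs, because $\chi$ is primitive. By induction $\ell$ divides every $P(D,\chi)$, and we conclude by lemma \ref{lem:chi}.
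\end{proof}

\subsection{From weight $2\ell$ to weight two}

The forms $\Phi_{f,\beta}$ for the two kinds of admissible pairs considered above lie in $\mathcal S=S_{2k}(\Gamma_0(M)\cap\Gamma^0(M))$. Let $\mathrm{Tr}$ be the trace to $\Gamma^0(M)$, divided by $\#(\Z/M)^\times$. The coset representative $\mat10j1$ changes $A$ into $A+Bj$ modulo $M$, and $B$ is prime to $M$. Hence $\mathrm{Tr}\,\Phi_{f,\beta}$ is the sum \eqref{eq:Phi} over all of $\mathcal Q(D_f,\beta)$.

\begin{lemma}\label{lem:lattice}
There are an $\OO_{(\ell)}$-lattice $\Lambda\subset S_{2k}(\Gamma^0(M))$, stable under $T_p$, and a linear map $\pi:\Lambda\to\OO/\ell$ with $\pi\circ T_p=a_p\pi$, such that these traces lie in $\Lambda$ and
\begin{equation}
\pi(\mathrm{Tr}\,\Phi_{f,\beta})\equiv-\Big(\frac{D_f}\ell\Big)P(f,\beta)\pmod\ell .
\end{equation}
\end{lemma}

\begin{proof}
Let $V$ be the module of binary forms of degree $2k-2$ over $\OO_{(\ell)}$, and let $\mathbb M=(\mathrm{Div}^0\,\mathbb P^1(\Q)\otimes V)_{\Gamma^0(M)}$ be the module of modular symbols. The cycles
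\[
Z_{f,\beta}=\sum_Q\kappa_f(Q)\,C_Q\otimes Q^{k-1}
\]
all lie in one eigenspace $\mathbb M^+$ of the reflection. Integration over a cycle is a functional on cusp forms, and the Petersson product turns it into a cusp form. This gives a linear Hecke-equivariant map $\mathbb M^+\to S_{2k}(\Gamma^0(M))$. After scaling by a constant it takes $Z_{f,\beta}$ to $\mathrm{Tr}\,\Phi_{f,\beta}$, by the unfolding in \cite{Kohnen}. By Eichler--Shimura its image $\Lambda$ is a lattice.

The kernel of this map consists of Eisenstein classes and torsion. The torsion comes from $H^0(\Gamma^0(M),V\otimes\Q/\Z)$, because $\mathbb M\cong H^1(\Gamma^0(M),V)$. So for $r\equiv1\pmod{M\ell}$ the operator $T_r-2$ is nilpotent on the kernel modulo $\ell$; compare \cite{AS}.

Since $\ell-1$ divides $2k-2$, summing the values of a polynomial over $\mathbb P^1(\F_\ell)$ defines a $GL(2,\F_\ell)$-invariant map $V\to\OO/\ell$. It sends $Q^{k-1}$ to the number of points where $Q\not\equiv0$, which is $-(D_f/\ell)$ modulo $\ell$. Combining it with $\Omega^{-1}\operatorname{Re}\int\eta$ gives a functional $\pi$ on $\mathbb M^+$ with Hecke eigenvalues $a_r$ for $r\nmid M\ell$. As $a_r\not\equiv2$ for some $r\equiv1\pmod{M\ell}$, it factors through $\Lambda$.
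\end{proof}

\section{The Fourier transform at an auxiliary prime}\label{sec:p}

The plan is to choose a test function at $p$ that selects polynomials totally ramified at $p$, and then to show that $f_0$ reappears in the expansion of $\Theta$ at another cusp. Note that $p$ is inert in $F$.

\subsection{Euler factors at $p$}

We identify two sequences $(a_m)$, indexed by positive $m\in M^{-1}\Z$, if they agree on all multiples of some power of $p$. On these \emph{germs} the operator $U_p:(a_m)\mapsto(a_{pm})$ is invertible. We put
\begin{equation}
u=p^{1-k}U_p,\qquad X=u^{-1}.
\end{equation}
On $\mathcal S$ we have $u^2-p^{1-k}uT_p+p=0$, so $u$ acts invertibly on $\mathcal S+u\mathcal S$. This sum is direct, because a non-zero form $g(pz)$ with $g\in\mathcal S$ does not lie in $\mathcal S$. Hence $\mathcal S\oplus u\mathcal S$ embeds in the space of germs.

Let $\Phi^\circ_{f,\beta}$ be the part of $\Phi_{f,\beta}$ with $p\nmid A$. For $q\neq p$ we have $I_q(f,pA,pm)=I_q(f,A,m)$, by \eqref{eq:inv}. This gives the following rule. Let $\lambda=\sum_i\lambda_iX^i$ be a Laurent polynomial, and replace $I_p(f,A,m)$ by $\lambda_{\ord_pA}$ in \eqref{eq:am}. Then the resulting sequence has germ $\lambda\,\Phi^\circ_{f,\beta}$.

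Write $f^{[r]}(x)=p^{3r}f(x/p^r)$.

\begin{lemma}\label{lem:euler}
Let $(f,\beta)$ be admissible. On coefficients with $p^2|m$ we have:
\begin{itemize}
\item[(i)] $\Phi^\circ_{f^{[r]},\,p^{3r}\beta}=U_p^{3r}\Phi^\circ_{f,\beta}$;
\item[(ii)] $(1-X^2)\Phi^\circ_{f,\beta}=\Phi_{f,\beta}$ if $f$ is an Eisenstein polynomial at $p$;
\item[(iii)] $(1-X^2)\Phi^\circ_{f_0,1}=(1-X)^2\Phi_{f_0,1}$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (i) follows from \eqref{eq:am} and the last substitution in \eqref{eq:inv}.

For (ii), suppose that $p|A$ and that $Y$ is integral. Then $\ord W=1$ and $\ord AH=2$. So the weight vanishes unless $\ord A=2$, when it is $\rho(W/p)^2$. As $B$ varies modulo $A$, the element $W/p$ runs through the $\F_p$-lines of $\OO/p$ other than $\F_p\delta$. Since $\rho(\delta)=1$, we get $I_p=-1$.

For (iii), we have $I_p(f_0,A,m)=\psi_p(m/2A)+\psi_p(-m/2A)$ whenever $p|A$. So $X$ takes the terms of \eqref{eq:am} with $\ord A=i\geq1$ to those with $\ord A=i+1$, and the terms with $\ord A=1$ give $2X\Phi^\circ$. Thus $(1-X)(\Phi-\Phi^\circ)=2X\Phi^\circ$. Rearranging and multiplying by $1-X$ gives the claim.
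\end{proof}

\subsection{A test function and its transform}

At $p$ we now take the test function $\kappa_p=1_{\Z_p^\times}(A)\,1_{\Z_p}(B)\,h(b,c)$, where $h=1_{\mathcal U_1}-p^31_{\mathcal U_2}$ and
\begin{equation}
\mathcal U_1=p^3\Z_p\times(p+p^2\Z_p),\qquad \mathcal U_2=p^3\Z_p\times(p^4+p^5\Z_p).
\end{equation}
The polynomials in $\mathcal U_1$ are Eisenstein, and those in $\mathcal U_2$ are of the form $f^{[1]}$ with $f$ Eisenstein.

Let $\varphi_\alpha$ represent $\kappa_p$ at $\alpha=s+3m\delta/4$. Let $G_p'$ be defined by \eqref{eq:rep} from $\omega_{\Nm\alpha}(w)\varphi_\alpha$, and let $I_p'$ be obtained from $G_p'$ as in \eqref{eq:I}.

\begin{lemma}\label{lem:transform}
For fixed $b$ and all $m$ sufficiently divisible by $p$, the factor $I_p'(f,A,m)$ vanishes unless $c$ lies in a fixed compact subset of $\Q_p$. For fixed $f$ with $D_f\neq0$ there is a Laurent polynomial $\lambda(f)$, with coefficients in $\Z[1/p,\mu_{p^\infty}]$, such that $I_p'(f,A,m)=\lambda(f)_{\ord A}$ for all $m$ sufficiently divisible by $p$. For large $r$,
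\begin{equation}\label{eq:difference}
\lambda(f_0^{[r+1]})-\lambda(f_0^{[r]})=\pm p^iX^j\,(1-pX)^2\,(1+pX+pX^2)\,\big(2+(p+1)X+2pX^2\big)
\end{equation}
with integers $i,j$ depending on $r$.
\end{lemma}

\begin{proof}
Fourier inversion in \eqref{eq:rep} gives
\[
\varphi_\alpha(A,v)=1_{\Z_p^\times}(A)\iint h(b,c)\,\psi_p\Big(\frac{v^3/\Nm\alpha-3bv-sc}{A}\Big)\,db\,dc .
\]
By the choice of $h$, this vanishes unless $p^2\leq|s|_p\leq p^5$. For $p$-adically small $m$ we then have $\alpha\in s(1+p\OO_p)$, so all symbols $(\alpha,A)_p$ are trivial. Moreover $\varphi_\alpha$ and its transform are equal to their values at $m=0$.

It follows that $I_p'$ is $|A|_p^{-1}$ times the integral over $(s,v)$ of a fixed locally constant function of compact support against $\psi_p((3bv-v^3/\Nm\alpha+sc)/A)$. If $|c|_p$ is large the integral over $s$ vanishes, which is the first assertion. At $m=0$ the numerator of the phase is $-sf(v/s)$, and this has no critical point when $D_f\neq0$. So $I_p'$ vanishes for large $\ord A$, uniformly for small $m$. For the remaining finitely many values of $\ord A$ we may put $m=0$.

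For $m=0$ and $|s|_p=p^j$ we have $\varphi_\alpha(A,v)=\phi_j(A/s,v/s)$, where
\[
\phi_j(a,x)=1_{\ord a=j}\iint h(b,c)\,\psi_p(f(x)/a)\,db\,dc .
\]
Its transform is $\widehat\phi_j(A/s,v/s)$, where $\widehat\phi_j=\omega_1(w)\phi_j$. Substituting $a=A/s$ and $x=v/s$, we see that $I'_p$ depends only on $\ord A$ and that
\begin{equation}\label{eq:lambda}
\lambda(f)=\iint\Xi(a,x)\,\psi_p(-f(x)/a)\,(pX)^{\ord a}\,\frac{da}{|a|_p}\,dx,\qquad \Xi=\sum_j(pu)^j\,\widehat\phi_j .
\end{equation}
The integral is taken one value of $\ord a$ at a time. This proves the second assertion.

To evaluate it we use
\begin{equation}\label{eq:shell}
\int_{\ord a=i}\psi_p(t/a)\,\frac{da}{|a|_p}=1_{\ord t\geq i}-p^{-1}1_{\ord t\geq i-1}.
\end{equation}
For $f\in\Z_p[x]$ let $\Pi_f(X)=\sum_{i\geq0}\#\{x\bmod p^i: f(x)\equiv0\}X^i$. Then
\begin{equation}\label{eq:igusa}
\Pi_{f^{[1]}}=1+X+pX^2+p^2X^3\,\Pi_f ,\qquad \Pi_{f_0}=\frac{1+2X}{1-X},
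\end{equation}
and $\Pi_f=1+X$ if $f$ is Eisenstein.

Write $\Xi=\Xi(0,0)1_{\Z_p^2}+\Xi'$, so that $\Xi'$ vanishes near the origin. On the support of $\Xi'$, small $a$ forces $x$ away from zero. By \eqref{eq:shell}, only boundedly many values of $\ord a$ then contribute to $\lambda(f_0^{[r]})$ for large $r$. So the contribution of $\Xi'$ is eventually independent of $r$. The contribution of $1_{\Z_p^2}$ to \eqref{eq:lambda} is $(1-X)\Pi_f-p^{-1}$. By \eqref{eq:igusa}, the left side of \eqref{eq:difference} is therefore
\[
\Xi(0,0)\,(p^2X^3)^r(1-X)\big(\Pi_{f_0^{[1]}}-\Pi_{f_0}\big)
=-\Xi(0,0)\,(p^2X^3)^rX(1-pX)\big(2+(p+1)X+2pX^2\big).
\]

Finally, $\widehat\phi_j(0,0)$ is the integral of $\phi_j$, and both terms of $h$ have mass $p^{-5}$. Put $X'=u/p$ and let $f$ be any Eisenstein polynomial. Then \eqref{eq:shell} and \eqref{eq:igusa} give
\[
\Xi(0,0)=p^{-5}(1-X')\big(\Pi_f(X')-\Pi_{f^{[1]}}(X')\big)=-p^{-4}X'^2(1-X')(1+pX'+pX'^2).
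\]
Since $X'=1/(pX)$, this equals $p^{-8}X^{-5}(1-pX)(1+pX+pX^2)$, and \eqref{eq:difference} follows.
\end{proof}

\subsection{The $q$-expansion principle and Theorems \ref{thm:one} and \ref{thm:infinite}}

Let $\mathcal R$ be the integral closure of $\Z_{(\ell)}$ in $\C$. We use the $q$-expansion principle in the following form \cite[\S1.6]{Katz}. If a holomorphic modular form of level prime to $\ell$ has coefficients in $\OO_{(\ell)}$, then its transform under any element of $SL(2,\Z)$ has coefficients in $\mathcal R$.

For a modular form $\theta$ we write $w_p\theta=\theta|\gamma$. Here $\gamma\in SL(2,\Z)$ is sufficiently close to $w^{-1}$ at $p$, and to $1$ at the other primes dividing the level. This is the action of $w\in SL(2,\Q_p)$. It commutes with removing the terms with $q|b$ for a prime $q\notin S$, since that operation comes from $SL(2,\Q_q)$.

\begin{proof}[\textbf{Proof of Theorem \ref{thm:one}}]
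Suppose that no such field exists. Fix $r\geq0$, and put $\beta=p^{3r}$ and $b_r=p^{2r}/3$, so that $f_0^{[r]}$ has $(b,c)=(b_r,0)$. Let $S$ be the set of primes dividing $Mp$. At $p$ take the test function above. At $q|M$ take the characteristic function of
\[
A\in\Z_q^\times,\qquad B\in\beta+2M\Z_q,\qquad (b,c)\in\mathcal N_q ,
\]
where $\mathcal N_q$ is a small compact open neighbourhood of $(b_r,0)$. We choose these neighbourhoods so small that every pair $(f,\beta)$ occurring in $\Theta$ is admissible. Only finitely many $c$ with $c^2<4b_r^3$ are integral away from $p$ and lie in the compact set of lemma \ref{lem:transform}. Shrinking $\mathcal N_2$, we may assume that $c=0$ is the only one of them with $(b_r,c)\in\mathcal N_2$.

Take $T$ from theorem \ref{thm:modular} and consider
\[
\Theta_1=(1-X^2)\Theta=\sum_f h(b,c)\,(1-X^2)\Phi^\circ_{f,\beta}\;\e(3b\tau).
\]
The sum is over the $f$ with $D_f>0$ that lie in the chosen neighbourhoods, are integral outside $S$, and have $b$ prime to $T$. By lemma \ref{lem:euler}, each summand is of the form $\Phi_{f',\beta'}$ or $-p^3U_p^3\Phi_{f',\beta'}$, with $(f',\beta')$ admissible and $f'$ Eisenstein at $p$. The coefficients $a_m$ with $p^2|m$ separate the elements of $\mathcal S\oplus u\mathcal S$. Hence, by theorem \ref{thm:modular}, $\Theta_1$ is a modular form of level prime to $\ell$ with values in this space.

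Extend $\mathrm{Tr}$ and $\pi$ so that they commute with $u$. Since $p^{k-1}\equiv1\pmod\ell$, we obtain a map
\[
\pi:\Lambda\oplus u\Lambda\longrightarrow\mathcal B=(\OO/\ell)[u]/(u^2-a_pu+p).
\]
Its kernel $\Lambda_0$ is again a lattice. Each $f'$ above defines a totally real cubic field $K$ that is totally ramified at $p$ and split at the primes dividing $M$. It is non-Galois because $p\equiv2\pmod3$. If $\ell|D_{f'}$, then $\pi(\mathrm{Tr}\,\Phi_{f',\beta'})=0$ by lemma \ref{lem:lattice}. Otherwise $K$ is unramified at $\ell$, so $\LL(K)$ is not a unit by our assumption, and the same vanishing follows from lemma \ref{lem:divisible}.

Thus $\mathrm{Tr}\,\Theta_1$ has coefficients in $\Lambda_0$. Applying the $q$-expansion principle to its coordinates in a basis, we conclude that
\begin{equation}\label{eq:qexp}
w_p\mathrm{Tr}\,\Theta_1\quad\text{has coefficients in }\Lambda_0\otimes\mathcal R .
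\end{equation}

We now compute the coefficient at $b_r$. We may apply $w_p$ to \eqref{eq:amTheta} term by term. Since $b_r$ is a unit outside $S$, the coefficient of $w_p\theta_\alpha^T$ at $b_r$ does not change when $T$ is enlarged. For each $\alpha$ we may therefore assume that $\alpha$ is a unit outside $S\cup T$. Proposition \ref{prop:theta} then shows that this coefficient is $\theta_\alpha(b_r)$ with $G_p$ replaced by $G_p'$.

By lemma \ref{lem:restrict}, the coefficient of $w_pa_m(\Theta)$ at $b_r$ is consequently the sum over $c$ of \eqref{eq:am}, with $I_p$ replaced by $I_p'$. For $m$ sufficiently divisible by $p$ only $c=0$ contributes. By lemmas \ref{lem:transform} and \ref{lem:euler}, the coefficient of $w_p\Theta_1$ at $b_r$ is
\[
\lambda(f_0^{[r]})\,U_p^{3r}\,(1-X)^2\,\Phi_{f_0,1}.
\]
Now \eqref{eq:qexp}, lemma \ref{lem:lattice} and \eqref{eq:P0} give
\[
\lambda(f_0^{[r]})\,(1-X)^2\,\LL(\Q)=0\qquad\text{in }\mathcal B\otimes\mathcal R .
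\]

This holds for every $r$, and $\LL(\Q)$ is a unit. So the product of $(1-X)^2$ and the right side of \eqref{eq:difference} vanishes in the non-zero ring $\mathcal B\otimes\mathcal R$. But in $\mathcal B$ we have $1+pX^2=a_pX$, and hence
\begin{align*}
(1-X)(1-pX)&=(a_p-p-1)X,\\
1+pX+pX^2&=(a_p+p)X,\\
2+(p+1)X+2pX^2&=(2a_p+p+1)X .
\end{align*}
By \eqref{eq:pcond} all of these are units, which is a contradiction. The rationality of $\LL(K)$ follows from \eqref{eq:Wald}.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:infinite}}]
Condition \eqref{eq:pcond} depends only on the Frobenius class of $p$ in $\Q(E[\ell],\delta)$. If one class satisfies it, then so do infinitely many primes $p$. Theorem \ref{thm:one} gives a field ramified at each of them, and therefore infinitely many fields. The primes required to split are included in $M$.

In case (i), the group $SL(2,\F_\ell)$ is perfect, so it lies in the image of the absolute Galois group of $F$. Multiplying complex conjugation by a suitable element of that Galois group, we obtain a class with $p\equiv-1\pmod{3\ell}$ and $a_p\equiv2\pmod\ell$. This class satisfies \eqref{eq:pcond}.

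In case (ii), fix a prime $p\geq17$ with $p\nmid N$ and $p\equiv2\pmod3$. Since $|a_p|\leq2\sqrt p<(p+1)/2$, the product in \eqref{eq:pcond} is a non-zero integer. The representation $E[\ell]$ is irreducible for all large $\ell$ \cite{Mazur}. So the hypotheses of theorem \ref{thm:one} hold for all but finitely many $\ell$.
\end{proof}

\appendix

\section{Cubic exponential sums}\label{app:sums}

Throughout this appendix $q\geq5$. For split $q$ and $n=1$ the following lemma is the identity of Duke--Iwaniec \cite{DI}; see \cite{MR} for a version over local fields. We include a proof that also covers inert primes.

\begin{lemma}\label{lem:DI}
Let $\psi'$ be a primitive additive character modulo $q^n$ with $n\geq1$, and let $t\in\Z_q^\times$. Let $e=1$ if $n=1$, and let $e$ be any integer if $n\geq2$. Then
\begin{equation}
\sum_{\substack{y\in\OO/q^n\\ \Nm y=t}}\rho(y)^e\,\psi'(\tr y)=\sum_{v\bmod q^n}\psi'(3v-v^3/t).
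\end{equation}
\end{lemma}

\begin{proof}
Let $n=1$. Let $z$ run over the elements of norm $t$ in the two \'etale quadratic algebras over $\F_q$. Then $v=\tr z$ takes each value twice, and $3v-v^3/t=\tr y$, where $y=-z^3/t$ again has norm $t$. One of the two algebras is $\OO/q$, and there $y$ has $1+\rho(y)+\bar\rho(y)$ preimages. In the other algebra the norm-one group has order prime to three, so $z\mapsto y$ is bijective. Twice the right side is thus
\[
2\sum_v\psi'(v)+\sum_y(\rho+\bar\rho)(y)\,\psi'(\tr y).
\]
The first sum vanishes, and $\bar\rho(y)=\rho(\bar y)$. This proves the case $n=1$.

Let $n\geq2$. On both sides only the residue classes of the critical points contribute, and these are the roots $r\in\Z_q$ of $r^2=t$. Put $v=r+x$ and $y=r(1+\delta x)/(1-\delta x)$ with $x\in q\Z_q$. Then $\rho(y)=1$, and the phases are $2r-3x^2/r+O(x^3)$ and $2r-12rx^2+O(x^3)$. Since $-3/r$ and $-12r$ differ by a square, the sums agree after a change of variable.
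\end{proof}

\begin{proof}[\textbf{Proof of Proposition \ref{prop:local}(i)}]
Both sides of \eqref{eq:rep} vanish unless $A$ and $b$ are integral. Put $n=\ord A\geq0$. We must show that
\begin{equation}\label{eq:FL}
\sum_{W\in\OO_q/A}\kappa_q(A,W,b)\,\psi_q\Big(-\frac{\tr\alpha W}A\Big)
=\rho(\alpha)^{-n}\sum_{v\bmod A}\psi_q\Big(\frac{3bv-v^3/\Nm\alpha}A\Big).
\end{equation}
This is trivial for $n=0$. If $b$ is a unit, it follows from lemma \ref{lem:DI} with $y=\alpha W/b$, $t=b\,\Nm\alpha$ and $\psi'(x)=\psi_q(-bx/A)$, after replacing $v$ by $-v$.

Assume now that $q|b$. For split $q$ we write $W=(W_1,W_2)$ and $\rho(W)=\sigma(W_1)\bar\sigma(W_2)$, where $\sigma$ is a cubic character of $\F_q^\times$.

\emph{The case $n=1$.} If $q|W$ then $q|H$, and the weight is zero. For inert $q$ the left side therefore vanishes. So does the right side, because cubing permutes $\F_q$. For split $q$ the remaining terms are $(W_1,0)$ and $(0,W_2)$, with weights $\bar\sigma(W_1)$ and $\sigma(W_2)$. With $\mathfrak g(\sigma)=\sum_x\sigma(x)\psi_q(-x/A)$, both sides equal $\sigma(\alpha_1)\mathfrak g(\bar\sigma)+\bar\sigma(\alpha_2)\mathfrak g(\sigma)$.

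For $n\geq2$, the terms with $q\nmid W$ cancel. Indeed, if $W_1$ is a unit, then adding a multiple of $q^{n-1}$ to it changes neither $W_2\equiv b^3/W_1$ nor the weight. On the right side the terms with $q\nmid v$ cancel in the same way.

\emph{The case $n=2$.} The remaining terms have $W=qW'$ with $W'$ a unit, and weight $\rho(W')^2$. Their sum is $\rho(\alpha)^{-2}$ times a Gauss sum for $\bar\rho$. This Gauss sum is $\mathfrak g(\sigma)\mathfrak g(\bar\sigma)=q$ for split $q$. For inert $q$ it is $q\bar\rho(\delta)=q$, as one sees by summing over $\F_q$-lines. The right side is also $q\rho(\alpha)^{-2}$.

\emph{The case $n\geq3$.} We claim that the terms in which $q|W$ and $H$ is a unit cancel. For these terms $q^3|\Nm W$, and the weight is $(W,AH)_q$.

If $q$ is split, say with $q^2|W_1$, add a multiple of $q^{n-1}$ to $W_2$. This preserves $H$ modulo $q$. It therefore preserves the weight, which by \eqref{eq:t} is $(W_1,AH)_\fq^2$.

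If $q$ is inert, then $q^2|W$, and we add an element of $q^{n-1}\OO_q$ to $W$. This again preserves $H$ modulo $q$. If $\ord W\leq n-2$, the symbol is unchanged. If $\ord W\geq n-1$, then $AH$ is a cube and the weight remains $1$.

In each case the additive character sums to zero, which proves the claim.

The only other terms are those with $q^3|Y$. If $q^2\nmid b$ there are none, and the right side of \eqref{eq:FL} vanishes as well, as we see by adding multiples of $q^{n-2}$ to $v\in q\Z_q$. If $q^2|b$, each side of \eqref{eq:FL} is $q^2$ times its value at $(A/q^3,b/q^2)$. The identity follows by induction on $n$.
\end{proof}

\begin{proof}[\textbf{Proof of Proposition \ref{prop:local}(ii)}]
The transform $G_q$ vanishes unless $A$ and $\alpha$ are integral, and it depends only on $b$ modulo $qA$. By Fourier inversion, \eqref{eq:rep} therefore holds with a locally constant function $\varphi$ of bounded support on the set $A\neq0$. It remains to extend $\varphi$ across $A=0$.

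Write $\alpha=q^j\alpha_0$ with $\alpha_0\in\OO_q\setminus q\OO_q$, and let $n=\ord A\geq j+2$. For a unit $b$ we have
\[
G_q=q^j\sum_{\substack{W\in\OO/q^{n-j}\\ \Nm W=b^3}}\rho(W)^n\,\psi_q\Big(-\frac{q^j\tr\alpha_0W}{A}\Big).
\]
If $\alpha_0$ is not a unit, the phase has no critical point modulo $q$. Then $G_q=0$, and so $\varphi(A,v)=0$. If $\alpha_0$ is a unit, lemma \ref{lem:DI} gives
\[
G_q=(\alpha,A)_q^{-1}|A|_q^{-1}\,1_{\Z_q^\times}(b)\int_{\Z_q}\psi_q\Big(\frac{q^j(3bv-v^3/\Nm\alpha_0)}A\Big)\,dv .
\]
Only those $v$ with $v^2\equiv b\,\Nm\alpha_0\pmod q$ contribute to the integral. We may thus replace the condition that $b$ be a unit by the condition that $v$ be a unit. Rescaling $v$ gives $\varphi(A,v)=q^j1_{q^j\Z_q^\times}(v)$. In both cases $\varphi$ is independent of $A$ for $\ord A\geq j+2$, and it extends to an element of $C_c^\infty(\Q_q^2)$.
\end{proof}

\end{document}
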